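\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}\newcommand{\ft}{\mathfrak t}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\nc}{\mathrm{nc}}
\newcommand{\Gys}{{\textstyle\bigwedge}}

\title{Automorphic Lefschetz properties for the classical groups}
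\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An inclusion $H\subset G$ of anisotropic reductive groups over $\Q$ gives a
virtual restriction map and a Gysin map between the cohomology groups of their
congruence manifolds. For classical groups we show that the maps induced between
strongly primitive components are injective, unless they vanish for a pointwise
reason. This proves Bergeron's conjectures on restriction and Gysin maps between
the groups $O(p,q)$, and on Gysin maps between the groups $U(p,q)$, for all
signatures and all partitions. For the hyperplane sections of $O(p,q)$, $p,q\geq3$,
it extends his ranges of injectivity from $p+q-4$ to $p+q-3$ and from $(q-p-3)/2$
to $q-2$. Each new bound is optimal for infinitely many $(p,q)$.

The main step is a local theorem, valid for all real reductive pairs. It detects a
cohomological representation in a restricted or induced representation through the
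degree of an algebraic map. The global input is the weak transfer from classical
groups to general linear groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $N$ be a smooth hyperplane section of a smooth projective variety $M$ of
dimension $n$. By the theorems of Lefschetz, the restriction $H^i(M)\to H^i(N)$ is
injective for $i\leq n-1$, and the Gysin map $H^i(N)\to H^{i+2}(M)$ is injective
for $i\leq n-2$. Bergeron \cite{B} proved analogues of these statements, in small
degree, for the arithmetic manifolds of $U(p,q)$ and $O(p,q)$, and conjectured what
happens in the other degrees. We prove here a criterion which holds in all degrees
and for all classical groups.

\subsubsection*{The objects}

Let $G$ be a connected reductive anisotropic $\Q$-group whose real centre is
compact. Put $G_0=G(\R)^0$ and $G(\Q)^+=G(\Q)\cap G_0$. Let $\theta$ be a Cartan
involution, $K=G_0^\theta$, $X=G_0/K$, and let $\fg=\fk\oplus\fp$ be the
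complexified Cartan decomposition. Congruence subgroups $\Gamma$ are taken small
enough to be torsion free and contained in $G_0$. Cohomology has complex
coefficients, and $H^*(Sh^0G)=\varinjlim_\Gamma H^*(\Gamma\backslash X)$.

Matsushima's formula decomposes $H^*(Sh^0G)$ according to the cohomological
unitary representations $\pi$ of $G_0$. Each $\pi$ has a lowest cohomological
degree $R(\pi)$ and determines an irreducible $K$-submodule
$V(\pi)\subset\Lambda^{R(\pi)}\fp$. The $\pi$-component in degree $R(\pi)$ is
called \emph{strongly primitive}; we denote it by $H^\pi(Sh^0G)$. The sum of these
spaces is $H^*_{\mathrm{prim}+}(Sh^0G)$.

We call $G$ \emph{classical} if it is the restriction of scalars, from a totally
real field, of an inner form of a quasi-split special orthogonal, symplectic or
unitary group. As in \cite{B}, $G^\nc=O(p,q)$ means that $G_0$ is $SO_0(p,q)$ up to
compact factors, and likewise for $U(p,q)$.

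\subsubsection*{The restriction map and the Gysin map}

Let $H\subset G$ be a $\theta$-stable connected reductive $\Q$-subgroup with
compact real centre. Its objects carry a prime: $K',\fp',X',\Gamma'$. Put
$d=\dim X-\dim X'$, and let $e_\perp\in\Lambda^d\fp$ be a unit vector spanning the
top exterior power of the orthogonal complement of $\fp'$.

The immersions $j_g:(H\cap g^{-1}\Gamma g)\backslash X'\to\Gamma\backslash X$,
$x\mapsto gx$, define the \emph{virtual restriction}
\[
\Res_H^G:H^k(Sh^0G)\longrightarrow\prod_{g\in G(\Q)^+}H^k(Sh^0H).
\]
For $\Gamma\cap H=\Gamma'$ there is also the Gysin map, or ``cup product with
$[Sh^0H]$'',
\[
\Gys_H^G:H^k(\Gamma'\backslash X')\longrightarrow H^{k+d}(\Gamma\backslash X).
\]
We say that this map, or a projection of it, is \emph{injective} on a subspace of
$H^k(Sh^0H)$ if, for every small enough $\Gamma'$, it is injective on the classes of
level $\Gamma'$ for some congruence subgroup $\Gamma$ with $\Gamma\cap H=\Gamma'$.
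This is the sense of \cite[\S8.3]{B}.

\subsubsection*{Earlier work}

In rank one the Lefschetz properties are known, by Venkataramana \cite{Ve} and
Bergeron--Clozel \cite{BC2,BC3}. For noncompact quotients see also \cite{NR}.

In higher rank, the restriction problem for $U(p,q)$ was solved by Bergeron
\cite{B2}, using Venkataramana's criterion in terms of the cycle class of the
compact dual. For $O(p,q-r)\subset O(p,q)$ that class is a power of an Euler class
of degree $p$. When $p$ is even it can be used to show that $\Res_H^G$ or
$\Gys_H^G$ does not vanish, but when $p$ is odd it is zero.

The other method, due to Harris--Li \cite{HL} and developed in \cite{B}, needs a
branching theorem for cohomological representations. In \cite{B} this is mainly
obtained from discrete series by the theta correspondence, and the resulting
restriction theorem \cite[Thm.~8.3]{B} concerns rectangular partitions. For the
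strongly primitive part of the Gysin map, \cite{B} treats the fundamental class,
following Tong--Wang \cite{TW}, and small degrees. Cossutta \cite{C} treats
rectangular partitions for $U(p,q)$.

\subsubsection*{Statement of the main results}

\begin{thm}\label{main}
\begin{enumerate}
\item Suppose that $H$ is classical, and fix a cohomological representation
$\sigma$ of $H_0$. The map
\[
H^{R(\sigma)}_{\mathrm{prim}+}(Sh^0G)\longrightarrow\prod_g H^\sigma(Sh^0H),
\]
given by $\Res_H^G$ and projection, is \textbf{injective} on the sum of those
$H^\pi(Sh^0G)$ for which $V(\pi)$ is not orthogonal to $V(\sigma)$ in $\Lambda\fp$.
It is zero on the other summands.
\item Suppose that $G$ is classical, and fix a cohomological representation $\pi$
of $G_0$. The map
\[
H^{R(\pi)-d}_{\mathrm{prim}+}(Sh^0H)\longrightarrow H^\pi(Sh^0G),
\]
given by $\Gys_H^G$ and projection, is \textbf{injective} on the sum of those
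$H^\sigma(Sh^0H)$ for which $V(\pi)$ is not orthogonal to $V(\sigma)\wedge e_\perp$.
It is zero on the other summands.
\end{enumerate}
\end{thm}

In each part the other group is arbitrary, and the pair need not be symmetric.

In the next three theorems all groups are classical and the embeddings are the
standard ones. For $O(p,q)$ the strongly primitive cohomology is a sum of spaces
$H^\lambda$, indexed by the orthogonal partitions $\lambda\subset p\times q$. For
$U(p,q)$ it is a sum of spaces $H^{\lambda,\mu}$, indexed by compatible pairs; see
\S\ref{partitions}. We write $\hat\lambda$ for the complementary partition. We say
that $(r^p)$ \emph{fits} in a skew diagram if each of its $p$ rows has at least $r$
boxes.

\begin{thm}\label{orth}
Let $G^\nc=O(p,q)$ and, in 1 and 2, $H^\nc=O(p,q-r)$ with $1\leq r<q$.
\begin{enumerate}
\item Let $\lambda$ be orthogonal in $p\times q$. On $H^\lambda(Sh^0G)$, the
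strongly primitive projection of $\Res_H^G$ is \textbf{injective}, with values in
$\prod_gH^\lambda(Sh^0H)$, if $(r^p)$ fits in $\hat\lambda/\lambda$. Otherwise it
is zero.
\item Let $\lambda$ be orthogonal in $p\times(q-r)$. On $H^\lambda(Sh^0H)$, the
strongly primitive projection of $\Gys_H^G$ is \textbf{injective}, with values in
$H^{\lambda+(r^p)}(Sh^0G)$, if $(r^p)$ fits in $\hat\lambda/\lambda$. Otherwise it
is zero.
\item Let $\alpha\in H^{(k^p)}(Sh^0G)$ and $\beta\in H^{(l^p)}(Sh^0G)$ be nonzero.
Some product $g^*\alpha\wedge\beta$, $g\in G(\Q)^+$, has a nonzero strongly
primitive projection if and only if $k+l\leq q/2$. That projection lies in
$H^{((k+l)^p)}(Sh^0G)$.
\end{enumerate}
\end{thm}

These are Conjectures 8.4, 8.13 and 8.8 of \cite{B}.

\begin{thm}\label{unit}
Let $G^\nc=U(p,q)$.
\begin{enumerate}
\item Let $H^\nc=U(p,q-r)$ and let $(\lambda,\mu)$ be compatible in $p\times(q-r)$.
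On $H^{\lambda,\mu}(Sh^0H)$, the strongly primitive projection of $\Gys_H^G$ is
\textbf{injective}, with values in $H^{\lambda+(r^p),\mu}(Sh^0G)$, if $(r^p)$ fits
in $\mu/\lambda$. Otherwise it is zero.
\item Let $H^\nc=O(p,q)$. On a holomorphic component
$H^{\lambda,p\times q}(Sh^0G)$, the strongly primitive projection of $\Res_H^G$ is
\textbf{injective} if $\lambda$ is orthogonal, and zero otherwise. The class of
$Sh^0H$ in $H^{pq}(Sh^0G)$ is nonzero.
\end{enumerate}
\end{thm}

Part 1 is Conjecture 3.2 of \cite{B}. Part 2 proves the holomorphic part of
Conjecture 8.6, and removes the hypothesis ``$pq$ even'' from \cite[Thm.~1.7]{B}.

The last theorem concerns the whole cohomology in small degree. It improves
\cite[Thm.~1.4]{B}, where the two bounds are $p+q-4$ and $(q-p-3)/2$.

\begin{thm}\label{degrees}
Let $G^\nc=O(p,q)$, $H_1^\nc=O(p,q-1)$ and $H_2^\nc=O(p-1,q)$, with $p,q\geq3$.
\begin{enumerate}
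\item $\Res_{H_1}^G\times\Res_{H_2}^G$ is \textbf{injective} on $H^k(Sh^0G)$ for
$k\leq p+q-3$. If $p$ and $q$ are even, it is not injective for $k=p+q-2$.
\item $\Gys_{H_1}^G$ is \textbf{injective} on $H^k(Sh^0H_1)$ for $k\leq q-2$. If $p$
is even and $q$ is odd, it is not injective for $k=q-1$. The same holds for $H_2$,
with $p$ and $q$ exchanged.
\end{enumerate}
\end{thm}

The passage from local to global follows Burger--Sarnak \cite{BS}, Harris--Li
\cite{HL} and Bergeron \cite{B}. The isolation argument of \S\ref{isolation} extends
that of Bergeron--Clozel. It uses the weak transfer \cite{Sh}, which rests on the
weighted fundamental lemma; that lemma is proved in the recent preprint \cite{HD}.

The new ingredient is \S\ref{local}. We use Flensted-Jensen's duality
\cite{FJ1,FJ2} to turn matrix coefficients into functions on the complex group. For
a cohomological representation these functions are nonnegative. Li \cite{Li} and
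Harris--Li already exploited such positivity, by integrating against a coefficient of
a discrete series. Our target representation need not be tempered. We observe instead
that certain unipotent integrals of these functions are constant, because they are
degrees of algebraic maps. We then show that this forces an atom in the spectral
measure.

\section{Cohomological representations}

\subsection{The theory of Vogan and Zuckerman}

Let $U\subset G_\C$ be the compact real form with Lie algebra $\fk_0\oplus i\fp_0$;
the subscript $0$ denotes real Lie algebras. Give $\fg$, and hence $\Lambda\fg$, a
Hermitian product invariant under $U$ and $\theta$. Let $\chi_0$ be the
infinitesimal character of the trivial representation.

Let $\ft_0$ be a Cartan subalgebra of $\fk_0$. An element $Z\in i\ft_0$ gives a
decomposition $\fg=\bar\fu\oplus\fl\oplus\fu$ according to the sign of the
eigenvalues of $\ad Z$. Put $\fq=\fl\oplus\fu$, $\bar\fq=\fl\oplus\bar\fu$ and
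$R=\dim\fu\cap\fp$. Let $e=e(\fq)$ be a unit vector of $\Lambda^R(\fu\cap\fp)$. It
is a highest weight vector, of weight $2\rho(\fu\cap\fp)$, of an irreducible
$K$-module $V(\fq)\subset\Lambda^R\fp$. Let $L$ be the centralizer of $Z$ in $G_0$,
and let $\hat X_L\subset\hat X$ be the compact dual symmetric spaces. We use the
following facts \cite[Thm.~2.5, \S3, Thm.~4.1, Prop.~6.1]{VZ}, \cite{V1}.
\begin{itemize}
\item[(V1)] There is a unique irreducible $(\fg,K)$-module $A_\fq$ which has
infinitesimal character $\chi_0$, contains $V(\fq)$, and all of whose $K$-types have
highest weight $2\rho(\fu\cap\fp)$ plus a sum of weights of $\fu\cap\fp$.
\item[(V2)] The $A_\fq$ are the irreducible unitary modules with nonzero
$(\fg,K)$-cohomology. An irreducible unitary module which has infinitesimal character
$\chi_0$ and contains $V(\fq)$ is $A_\fq$.
\item[(V3)] $V(\fq)$ occurs once in $A_\fq$, and is the only $K$-type common to
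$A_\fq$ and $\Lambda\fp$. Its highest weight vectors in $\Lambda\fp$ are the
$e\wedge c$ with $c\in\Lambda(\fl\cap\fp)^{L\cap K}\cong H^*(\hat X_L)$.
\end{itemize}
For $\pi=A_\fq$ we have $R(\pi)=R$ and $V(\pi)=V(\fq)$. We also view $V(\pi)$ as a
subspace of $\pi$.

A $k$-form on $\Gamma\backslash X$ is a $K$-map
$\Lambda^k\fp\to C^\infty(\Gamma\backslash G_0)$ \cite{BW}. We say that it is
\emph{carried} by a submodule if it vanishes on the orthogonal complement. A harmonic
form in $H^\pi$ is the projection onto $V(\pi)$ followed by an intertwining map
$\pi\to L^2(\Gamma\backslash G_0)$. By (V3), the $\pi$-component in degree $R+j$ is
\begin{equation}\label{isotypic}
H^\pi\otimes H^j(\hat X_L).
\end{equation}
Evaluation on the vectors $e\wedge c$ shows that, for an invariant form
$c_0\in H^j(\hat X)$, the product of $\omega\in H^\pi$ with $c_0$ is
$\omega\otimes c_0|_{\hat X_L}$.

\subsection{The orthogonal and unitary groups}\label{partitions}

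We follow \cite[\S2]{B}. For $\lambda\subset p\times q$ put
$\hat\lambda_i=q-\lambda_{p+1-i}$. A pair $\lambda\subset\mu\subset p\times q$ is
\emph{compatible} if two consecutive rows of $\mu/\lambda$ always occupy either the
same columns or disjoint sets of columns. A partition $\lambda$ is \emph{orthogonal}
if $(\lambda,\hat\lambda)$ is compatible. With $E=\C^p$ and $F=\C^q$, recall that
\begin{equation}\label{cauchy}
\Lambda(E\otimes F)=\bigoplus_{\lambda\subset p\times q}E^\lambda\otimes F^{\lambda^*}
\end{equation}
under $GL(E)\times GL(F)$, where $\lambda^*$ is the conjugate partition.

For $O(p,q)$ we have $\fp=E\otimes F$. Take orthonormal eigenbases $(\varepsilon_i)$
and $(\gamma_j)$ for $Z$, with decreasing eigenvalues and
$\bar\varepsilon_i=\varepsilon_{p+1-i}$. Then $\fu\cap\fp$ is spanned by the
$\varepsilon_i\otimes\gamma_j$, $j\leq\lambda_i$, for an orthogonal partition
$\lambda$, and every orthogonal partition occurs. With the obvious notation,
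\begin{equation}\label{rows}
e(\fq)=\bigwedge_{i=1}^p(\varepsilon_i\otimes x_i),\qquad
x_i=\gamma_1\wedge\dots\wedge\gamma_{\lambda_i}.
\end{equation}
This is a highest weight vector in \eqref{cauchy}, so
$V(\fq)\subset E^\lambda\otimes F^{\lambda^*}$. The space $H^\lambda$ is the sum of
the $H^\pi$ with partition $\lambda$.

For $U(p,q)$ we have $\fp=\fp^+\oplus\fp^-=(E\otimes F^*)\oplus(E^*\otimes F)$, and
the $A_\fq$ correspond to the compatible pairs $(\lambda,\mu)$. The vector $e(\fq)$
is the product of two vectors of the form \eqref{rows}, one of type $\lambda$ in
$\Lambda\fp^+$ and one of type $\hat\mu$ in $\Lambda\fp^-$.

\subsection{Restriction between $K$-types}

\begin{lem}\label{Ktypes}
Consider $O(p,q-r)\subset O(p,q)$.
\begin{enumerate}
\item Let $\pi$ have partition $\lambda$. There is a $\sigma$ with $V(\sigma)$ not
orthogonal to $V(\pi)$ if and only if $(r^p)$ fits in $\hat\lambda/\lambda$. Any such
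$\sigma$ has partition $\lambda$.
\item Let $\sigma$ have partition $\lambda\subset p\times(q-r)$. There is a $\pi$
with $V(\pi)$ not orthogonal to $V(\sigma)\wedge e_\perp$ if and only if $(r^p)$ fits
in $\hat\lambda/\lambda$. Any such $\pi$ has partition $\lambda+(r^p)$.
\end{enumerate}
Part 2 also holds for $U(p,q-r)\subset U(p,q)$, with the pairs $(\lambda,\mu)$ and
$(\lambda+(r^p),\mu)$ and the diagram $\mu/\lambda$.
\end{lem}

\begin{proof}
Write $\fp'=E\otimes F'$. The inclusion $\Lambda\fp'\subset\Lambda\fp$ commutes with
$GL(E)$, and $GL(E)$ acts on $e_\perp$ by $\det^r$. By \eqref{cauchy}, the new
partition must be $\lambda$ in 1 and $\lambda+(r^p)$ in 2. In both cases the new skew
diagram is obtained by shortening each row by $r$. So the new partition is orthogonal
exactly when $(r^p)$ fits.

Suppose that it is. Choose a parabolic subalgebra with the new partition. After
conjugating it by $O(p)$, we may assume that $\fq$ and $\fq'$ use the same basis
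$(\varepsilon_i)$. Write $e(\fq)$ as in \eqref{rows}. The vector $e(\fq')$ in 1, or
$\pm e(\fq')\wedge e_\perp$ in 2, is $\bigwedge_i(\varepsilon_i\otimes y_i)$, where
$y_i$ is decomposable and has the same degree $n_i$ as $x_i$. For $k\in SO(q)$, its
scalar product with $ke(\fq)$ is $\prod_i\langle y_i,kx_i\rangle$. By analyticity it
suffices to show that no factor vanishes identically.

If $2n_i\neq q$, this holds because $\Lambda^{n_i}F$ is irreducible. If $2n_i=q$,
then $\Lambda^{n_i}F$ has two inequivalent irreducible summands, and a decomposable
vector lies in one of them only if its span is totally isotropic. In 1 the span of
$y_i$ lies in $F'$ and has more than half its dimension. In 2 it contains a nonzero
real vector. So $y_i$ has a nonzero component in both summands, as required.

In the unitary case, apply \eqref{cauchy} to $\fp^+$ and $\fp^-$ separately:
$e_\perp$ adds $(r^p)$ to both $\lambda$ and $\hat\mu$. The scalar product is again a
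product of matrix coefficients, now of the irreducible $U(q)$-modules $\Lambda^nF$
and $\Lambda^nF^*$.
\end{proof}

\section{Isolation of cohomological representations}\label{isolation}

Let $G$ be classical, and let $N$ be the dimension of the standard representation of
the dual group. At each real place, an infinitesimal character gives a multiset of $N$
complex numbers. For $\chi_0$ these are distinct elements of $\frac12\Z$, except that
$0$ occurs twice for even orthogonal groups.

We use two known results. First, a discrete automorphic representation of $G$ has the
same infinitesimal character as a self-dual (in the unitary case, conjugate self-dual)
formal sum $\boxplus_i\,\tau_i\boxtimes[\ell_i]$, where the $\tau_i$ are unitary
cuspidal representations of general linear groups. This is the weak transfer of Arthur
and Shin \cite[\S2.5]{Sh}, together with \cite{HD}; see also \cite{BC2,BC3}. Second,
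the characters $(z/|z|)^k(z\bar z)^s$ in the archimedean parameters of the $\tau_i$
satisfy $|\mathrm{Re}\,s|\leq\frac12-\frac1{N^2+1}$ \cite{LRS,MS,BC1}. Thus the
multiset at each real place is a union of segments
\begin{equation}\label{segments}
\Big\{\tfrac k2+s+\tfrac{\ell-1}2-i:\ 0\leq i<\ell\Big\},\qquad
k\in\Z,\quad|\mathrm{Re}\,s|\leq\tfrac12-\tfrac1{N^2+1},
\end{equation}
and the multiset of triples $(k,s,\ell)$ is stable under $s\mapsto-s$.

\begin{prop}\label{isol}
Let $G$ be classical and $\pi$ cohomological. There is a neighbourhood $\mathcal N$ of
$\chi_0$ with the following property. If $\Gamma$ is a congruence subgroup and
$\varpi\subset L^2(\Gamma\backslash G_0)$ is irreducible, contains $V(\pi)$ and has
infinitesimal character in $\mathcal N$, then $\Hom_K(\Lambda^j\fp,\varpi)=0$ for
$j<R(\pi)$.
\end{prop}

\begin{proof}
It suffices to argue at each real place. If the infinitesimal character $\chi$ is
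$\chi_0$, use (V2) and (V3). Suppose that $\chi\neq\chi_0$ is close to $\chi_0$. Each
$s$ in \eqref{segments} is then close to $\frac12\Z$, hence close to $0$, and some $s$
is nonzero. The triples $(k,\pm s,\ell)$ give two nearly equal segments. So the group
is even orthogonal, $k=0$, $\ell=1$, and $\chi=(n-1,\dots,1,s)$ with $N=2n$.

The Hodge Laplacian acts on the nonzero space $\Hom_K(\Lambda\fp,\varpi)$ by a positive
multiple of $-s^2$. Hence $s$ is imaginary. If there were a compact Cartan subgroup,
unitarity would make $\chi$ conjugate to $\bar\chi$ under the Weyl group, and the
product $(n-1)!\,s$ of its coordinates would be real. So the group is $SO_0(p,q)$ with
$p$ and $q$ odd.

An irreducible unitary representation is unitarily induced, from a parabolic subgroup
$MAN$ such that $MA$ is the centralizer of $\mathrm{Im}\,\chi$, from a unitary
character of $A$ and a unitary representation of $M$ with real infinitesimal character
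\cite[Thm.~16.10]{Kn}. Here $M^0=SO_0(p-1,q-1)$. Hence, as a $K$-module, $\varpi$
embeds in $\mathrm{Ind}_{K_1}^K\varpi_1$, where $K_1=SO(p-1)\times SO(q-1)$ and
$\varpi_1$ is an irreducible unitary representation of $M^0$ with infinitesimal
character $(n-1,\dots,2,\pm1)$.

An irreducible unitary representation with the infinitesimal character of a
finite-dimensional representation is a module $A_{\fq_1}(\eta)$ \cite{SR}. For
$\varpi_1$, in suitable coordinates on the common maximal torus of $K_1$ and $K$, we
have $\eta=(1,\dots,1)$. After adding a multiple of $\eta$ to the element $Z$ that
defines $\fq_1$, we may assume that all its coordinates are positive. Let
$\fq\subset\fg$ be defined by $Z$. The nonzero weights of $\fp/\fp_1$, and those of
$\fk/\fk_1$, are the coordinates and their negatives. Therefore
$\eta+2\rho(\fu_1\cap\fp_1)=2\rho(\fu\cap\fp)$ and $\fl\cap\fk\subset\fk_1$.

Consider a $K$-type common to $\varpi$ and $\Lambda^j\fp$. By Frobenius reciprocity
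and \cite[Thm.~5.3]{VZ}, it contains a $K_1$-highest vector whose weight is
$2\rho(\fu\cap\fp)$ plus a sum of weights of $\fu_1\cap\fp_1$. The largest eigenvalue
of $Z$ on $\Lambda\fp$ is $2\rho(\fu\cap\fp)(Z)$, with eigenspace
$e(\fq)\wedge\Lambda(\fl\cap\fp)$. So the sum is empty, $j\geq\dim\fu\cap\fp$, and the
vector is $K$-highest. The $K$-type is thus $V(\fq)$. This applies in particular to
$V(\pi)$, so $R(\pi)=\dim\fu\cap\fp\leq j$.
\end{proof}

We shall use this in the following form, which is the ``isolation under the condition
$d=0$'' of \cite{B}. For a current $\omega$, let $\omega_\varpi$ denote its
$\varpi$-isotypic component, which is a smooth form.

\begin{cor}\label{detect}
Let $\omega$ be a closed current of degree $R(\pi)$ on $\Gamma\backslash X$. Suppose
that $\omega_\varpi$ is nonzero on $V(\pi)$ for some $\varpi$ with infinitesimal
character in $\mathcal N$. Then the class of $\omega$ has a nonzero projection to
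$H^\pi$.
\end{cor}

\begin{proof}
The cocycle $\omega_\varpi$ is not a coboundary, by Proposition \ref{isol}. So $\varpi$
is cohomological, and $\varpi=\pi$ by (V2).
\end{proof}

\section{Restriction and induction of cohomological representations}\label{local}

This section concerns only real groups, which need not be classical. The letter $c$
denotes positive constants depending on normalizations of measures. We write $Q,\bar Q,N$ for
the subgroups of $G_\C$ with Lie algebras $\fq,\bar\fq,\fu$.

\subsection{Passage to the complex group}

Every $g\in G_\C$ can be written $g=u\exp(Y)k$ with $u\in U$, $Y\in\fp_0$, $k\in K_\C$.
This gives an analytic diffeomorphism $U\times_K(\fp_0\times K_\C)\cong G_\C$
\cite{Mo}. In these coordinates Haar measure is
\begin{equation}\label{haar}
dg=J(Y)\,du\,dY\,dk,\qquad
J(Y)=\det\nolimits_{\fp_0}\frac{\sinh(2\ad Y)}{2\ad Y}.
\end{equation}
Indeed, modulo $\fk$, the variable $Y$ contributes $\sinh(\ad Y)/\ad Y$ on $\fp_0$, and
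$u$ contributes $\cosh(\ad Y)$ on $i\fp_0$. Note that $J(Y)\,dY$ is also the invariant
measure on $X$ in the coordinates $Y\mapsto\exp(2Y)K$.

Let $v$ be a $K$-finite vector in a unitary representation $\varpi$ of $G_0$. The group
$K_\C$ acts holomorphically on the $K$-span of $v$. Following Flensted-Jensen, put
\[
f_v(u\exp(Y)k)=\langle\varpi(\exp2Y)kv,kv\rangle.
\]
This function is left $U$-invariant, and $f_v(gk)=f_{kv}(g)$. Its formation commutes
with direct sums, direct integrals and restriction to $H$. Write $g\mapsto g^*$ for the
antiholomorphic anti-automorphism of $G_\C$ which is inversion on $U$, and
$g\mapsto\bar g$ for conjugation with respect to $G(\R)$.

\begin{lem}\label{mean}
If $\varpi$ is irreducible with infinitesimal character $\chi$, then
\[
\int_Uf_v(xug)\,du=\varphi_\chi(x)f_v(g)\qquad(x,g\in G_\C),
\]
where $\varphi_\chi$ is a zonal spherical function of $(G_\C,U)$ which depends only on
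$\chi$. It satisfies $\varphi_\chi(\bar x^{-1})=\overline{\varphi_\chi(x)}$. It is
constant near $1$ only if $\chi=\chi_0$, and $\varphi_{\chi_0}=1$.
\end{lem}

\begin{proof}
The function $f_v$ is analytic. Near $1$ it equals $\Phi(g^*g)$, where $\Phi$ is the
holomorphic extension of the coefficient $\langle\varpi(\cdot)v,v\rangle$. Let
$\natural$ be the projection of the enveloping algebra $\mathcal U(\fg)$ onto its centre
$\mathcal Z$, given by averaging over $U$. For $x=\exp Y$, with
$Y\in i\,\mathrm{Lie}(U)$ small, Taylor's formula gives the identity for $g$ near $1$,
with
\[
\varphi_\chi(\exp Y)=\sum_n\frac{2^n}{n!}\,\chi\big((Y^n)^\natural\big).
\]
The identity extends by analyticity. The other assertions follow from this series: the
adjoint of $\varpi(Y)$ is $\varpi(-\bar Y)$, and the elements $(Y^n)^\natural$ span
$\mathcal Z$.
\end{proof}

Fix a $K$-type $V$. Let $\mathcal X_V\subset\mathrm{Spec}\,\mathcal Z$ be the closure, in
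the usual topology, of the set of infinitesimal characters of irreducible unitary
representations containing $V$. Spherical functions depend continuously on their
parameter \cite[Ch.~IV]{He}. Since $|f_v(u\exp(Y)k)|\leq\|kv\|^2$, the functions
$\varphi_\chi$, $\chi\in\mathcal X_V$, are uniformly bounded on compact sets.

Let $\mathcal A$ be the set of smooth, compactly supported, $U$-bi-invariant probability
densities on $G_\C$. For $P\in\mathcal A$ put $\hat P(\chi)=\int P\varphi_\chi$ and
$P^\dagger(x)=P(\bar x^{-1})$. The transform takes convolution to product, and $\dagger$
to complex conjugation. Integration by parts shows that $\chi(z)\hat P(\chi)$ is bounded
on $\mathcal X_V$ for every $z\in\mathcal Z$. So $\hat P$ is continuous and vanishes at
infinity on $\mathcal X_V$.

Finally, let $v$ be a vector of type $V$ in any unitary representation, and let $\mu_v$
be its spectral measure on $\mathcal X_V$. Lemma \ref{mean} gives
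\begin{equation}\label{spectral}
\int_{G_\C}Pf_v=\int\hat P\,d\mu_v.
\end{equation}

\subsection{A criterion for an atom}

For $k\in Q\cap K_\C$ put $\Delta(k)=|\det(\Ad k|_{\fu\cap\fp})|^2$.

\begin{prop}\label{atom}
Let $f\geq0$ be a continuous left $U$-invariant function on $G_\C$ such that
\begin{itemize}
\item[(a)] $f(gk)=\Delta(k)f(g)$ for $k\in Q\cap K_\C$;
\item[(b)] $\int_{\fu\cap\fp}f(g\exp\xi)\,d\xi=m$ for all $g\in G_\C$, where
$0<m<\infty$.
\end{itemize}
Let $(\mu_j)$ be positive measures of bounded mass on $\mathcal X_V$ such that
$\int\hat P\,d\mu_j\to\int Pf$ for every $P\in\mathcal A$. Then every vague limit point
$\mu$ of $(\mu_j)$ has an atom at $\chi_0$. In particular, each neighbourhood of $\chi_0$
has positive $\mu_j$-measure for some $j$.
\end{prop}

\begin{proof}
We have $\int\hat P\,d\mu=\int Pf$ for all $P\in\mathcal A$.

\emph{Step 1: $|\varphi_\chi|\leq1$ on $G_\C$ for $\chi\in\operatorname{supp}\mu$.}
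Let $B$ be a closed ball centred at $0$ in $\fu\cap\fp$. For $P\in\mathcal A$ and any
$g$, condition (b) gives
\begin{align*}
\operatorname{vol}(B)\int P(x)f(gx)\,dx
&=\int\!\!\int_BP(x\exp\xi)f(gx\exp\xi)\,d\xi\,dx\\
&\leq m\|P\|_\infty\operatorname{vol}(\operatorname{supp}P\cdot\exp B).
\end{align*}
So $\int(M*P)f$ is bounded as $M$ runs through the compactly supported bi-invariant
probability measures. Let $M_x$ be the one carried by $UxU$. Take
$M=(M_x*M_x^\dagger)^{*n}$ and replace $P$ by $P*P^\dagger$. We find that
$\int|\varphi_\chi(x)|^{2n}|\hat P(\chi)|^2\,d\mu(\chi)$ is bounded in $n$. For each
$\chi$ there is a $P$ with $\hat P(\chi)\neq0$, and the assertion follows.

\emph{Step 2: $\int|\hat P|\,d\mu$ has a positive lower bound independent of
$P\in\mathcal A$.} Let $N_K=N\cap K_\C$. On the open cell $\bar QN$ we have coordinates
$g=s\exp(\xi)n$, with $s\in\bar Q$, $\xi\in\fu\cap\fp$, $n\in N_K$. In them
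$dg=d_ls\,d\xi\,dn$, where $d_ls$ is a left Haar measure. Put $a=\exp(tZ)$. The real
Jacobian of $\Ad a$ on $\fu\cap\fp$ is $\Delta(a)$. So (a) and a change of variable give
\begin{align*}
\int\varphi_\chi(a)\hat P(\chi)\,d\mu(\chi)&=\int f(ag)P(g)\,dg\\
&=\iiint f(asa^{-1}\exp\xi)\,P\big(s\exp(\Ad(a)^{-1}\xi)\,n\big)\,d_ls\,d\xi\,dn.
\end{align*}
As $t\to+\infty$, $asa^{-1}$ tends to the Levi component of $s$, and
$\Ad(a)^{-1}\xi\to0$. Step 1, Fatou's lemma and (b) now give
\[
\int|\hat P|\,d\mu\ \geq\ m\int_{N_K}\int_{\bar Q}P(sn)\,d_ls\,dn.
\]
The inner integral is positive and does not depend on $P$. Indeed, write $n=s_0u$ with
$s_0\in\bar Q$ and $u\in U$. The integral is then a modular factor of $s_0$ times
$\int_{\bar Q}P\,d_ls=c\int_{G_\C}P=c$.

\emph{Step 3.} Choose $P\in\mathcal A$ positive near $1$. By Step 1 and Lemma \ref{mean},
$|\hat P|<1$ on $\operatorname{supp}\mu\smallsetminus\{\chi_0\}$. Apply Step 2 to the
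convolution powers $P^{*n}$ and let $n\to\infty$. Dominated convergence gives
$\mu(\{\chi_0\})>0$.
\end{proof}

\subsection{The formula of Flensted-Jensen}

Let $\mathcal B=G_\C/\bar Q$, with its $U$-invariant probability measure $\nu$. Let
$\mathcal O=K\bar Q/\bar Q$, a closed $K_\C$-orbit of complex codimension $R$. Let
$\mathbf n$ be a unit vector in the top exterior power of $\bar\fu$. Writing
$g\in U\bar Q$, one sees that the Jacobian of $g$ at the base point of $\mathcal B$, with
respect to $\nu$, is $\|g\mathbf n\|^{-2}$.

For discrete series the next formula is due to Flensted-Jensen \cite{FJ2}; see also
\cite{Li}. We give a proof for all $A_\fq$. The pairing it uses is that of Schmid and
Vilonen \cite{SV}.

\begin{lem}\label{FJ}
For $w\in V=V(\fq)\subset A_\fq$,
\[
f_w(g)=\dim V\int_K|\langle w,ke\rangle|^2\,\|gk\mathbf n\|^{-2}\,dk.
\]
In particular $f_w\geq0$.
\end{lem}

\begin{proof}
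The normal bundle $\mathcal T$ of $\mathcal O$ has fibre
$\fp/(\bar\fq\cap\fp)\cong\fu\cap\fp$. By projecting $k^{-1}w$ to the top exterior power
of this fibre we obtain a holomorphic section $s_w$ of $\det\mathcal T$. For $w,w'\in V$
define a generalized function $\delta_{w,w'}$ on $\mathcal B$ as follows: contract a test
density with $s_w\otimes\overline{s_{w'}}$, and integrate over $\mathcal O$. With a
suitable normalization, the right side of the formula is
$\tilde f_w(g)=\langle\delta_{w,w},g^*\nu\rangle$. Schur orthogonality gives
$\langle\delta_{w,w'},\nu\rangle=\langle w,w'\rangle$.

Let $\fg$ act on generalized functions by holomorphic vector fields. Let $\mathcal M$ be
the $\mathcal U(\fg)$-module generated by the antilinear maps $w'\mapsto\delta_{w,w'}$,
$w\in V$. With $K$ acting by conjugation, it is a $(\fg,K)$-module generated by a copy of
$V$. Its infinitesimal character is $\chi_0$, as for all functions on $\mathcal B$.

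In local holomorphic coordinates $(z,t)$ with $\mathcal O=\{t=0\}$, an element of
$\mathcal M$ has the form
\[
w'\longmapsto\sum_\alpha a_\alpha(z)\,\overline{s_{w'}(z)}\,\partial_t^\alpha\delta(t),
\]
with $a_\alpha$ holomorphic. Filter $\mathcal M$ by the order in $\partial_t$. The $n$th
graded piece embeds in $H^0(\mathcal O,S^n\mathcal T\otimes\det\mathcal T)$. A $K$-type of
this space has a nonzero $\bar Q\cap K_\C$-map to the fibre, and such a map does not kill
the highest weight vector. So its highest weight is $2\rho(\fu\cap\fp)$ plus a sum of $n$
weights of $\fu\cap\fp$. Hence $V$ occurs once in $\mathcal M$, and by (V1) an irreducible
quotient of $\mathcal M$ is $A_\fq$.

Pairing with $\nu$ is a $K$-map $\mathcal M\to V$ which is the identity on $V$. It
therefore factors through the orthogonal projection $A_\fq\to V$. So for
$D\in\mathcal U(\fg)$, the holomorphic derivative $(D\tilde f_w)(1)$ equals
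$\langle Dw,w\rangle$, computed in $A_\fq$. This is also $(Df_w)(1)$. An analytic left
$U$-invariant function has the form $\Phi(g^*g)$ near $1$, with $\Phi$ holomorphic, and so
is determined by these derivatives. Thus $\tilde f_w=f_w$.
\end{proof}

\subsection{Two degree computations}

Let $\pi=A_\fq$ and $\sigma=A_{\fq'}$ be cohomological representations of $G_0$ and $H_0$,
and put $e'=e(\fq')$. We shall use twice the following remark. For $\xi\in\fu\cap\fp$, the
left-translated differential of $\exp$ at $\xi$, followed by the projection to $\fp$, is
an endomorphism of $\fu\cap\fp$. It has determinant $1$, because $\ad\xi$ raises the
eigenvalues of $\ad Z$.

\begin{lem}\label{degres}
Suppose that $R(\pi)=R(\sigma)$, and that the projection $w$ of $e'$ to $V(\pi)$ is
nonzero. Then $f_w|_{H_\C}$ satisfies the hypotheses on $f$ in Proposition \ref{atom}, for
$H$ and $\fq'$.
\end{lem}

\begin{proof}
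Positivity is Lemma \ref{FJ}. Condition (a) holds because $Q'\cap K'_\C$ acts on $w$ as
it does on $e'$. For (b), consider
\[
\Theta_g:(\fu'\cap\fp')\times\mathcal O\longrightarrow\mathcal B,\qquad
(\xi,b)\longmapsto g\exp(\xi)b.
\]
This is a morphism between smooth irreducible varieties of the same dimension, and its
degree does not depend on $g$.

Compute its real Jacobian at $(\xi,k\bar Q)$, $k\in K$. Translation by $g\exp(\xi)k$
contributes $\|g\exp(\xi)k\mathbf n\|^{-2}$. What remains is an isometry along
$\mathcal O$. In the normal directions, by the remark, it has the determinant of
$\Ad k^{-1}:\fu'\cap\fp'\to\fp/(\bar\fq\cap\fp)$, which is
$\langle e',ke\rangle=\langle w,ke\rangle$. So the Jacobian is a constant times the
integrand of Lemma \ref{FJ} at $g\exp\xi$, and
\[
\int_{\fu'\cap\fp'}f_w(g\exp\xi)\,d\xi=c\int\Theta_g^*\nu=c\deg\Theta_1.
\]
Since $w\neq0$, the Jacobian is not identically zero. So the degree is positive.
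\end{proof}

\begin{thm}\label{branching}
If $V(\pi)$ is not orthogonal to $V(\sigma)$, then $\sigma$ is a direct summand of the
unitary representation $\pi|_{H_0}$. The summand can be chosen so that the induced map
$H^{R(\pi)}(\fg,K;\pi)\to H^{R(\pi)}(\fh,K';\sigma)$ is an isomorphism.
\end{thm}

\begin{proof}
By \eqref{spectral}, Lemma \ref{degres} and Proposition \ref{atom}, the spectral measure
of $w$ under $H_0$ has an atom at $\chi_0$. As $w$ has $K'$-type $V(\sigma)$, it has a
nonzero projection to a copy of $\sigma$, by (V2). The restricted cocycle takes the value
$w$ at $e'$, so its image is nonzero. The complex of $\sigma$ has zero differential, and
both cohomology groups are lines.
\end{proof}

We turn to induction. Suppose that $R(\pi)=R(\sigma)+d$. Define a $K'$-map
$\beta:V(\pi)\to V(\sigma)$ by $\langle\beta x,y\rangle=\langle x,y\wedge e_\perp\rangle$.
For $\psi\in C_c(U\backslash G_\C)$ put
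\begin{equation}\label{rho}
\varrho(\psi)=\int_{\fp'_0}\int_{K_\C}\psi(\exp(Y)k)\,f_{\beta(ke)}(\exp Y)\,dk\,J'(Y)\,dY.
\end{equation}
By Lemma \ref{FJ} for $\sigma$, this is a positive Radon measure on $U\backslash G_\C$.

\begin{lem}\label{degind}
If $\beta\neq0$ and $P\in\mathcal A$, then $f(g)=\varrho\big(P(\,\cdot\,g^{-1})\big)$
satisfies the hypotheses on $f$ in Proposition \ref{atom}, for $G$ and $\fq$.
\end{lem}

\begin{proof}
The function $f$ is continuous, nonnegative and left $U$-invariant. Condition (a) follows
by translating $k$ in \eqref{rho}. For (b) it suffices to find $m>0$ such that
\begin{equation}\label{goal}
\int_{\fu\cap\fp}\varrho\big(\psi(\,\cdot\,\exp\xi)\big)\,d\xi=m\int_{G_\C}\psi
\qquad(\psi\geq0).
\end{equation}
By \eqref{haar} for $H$,
\[
\varrho(\psi)=c\int_{K'_\C\backslash K_\C}\int_{H_\C}\psi(hk)f_{\beta(ke)}(h)\,dh\,dk.
\]
Insert Lemma \ref{FJ}. On $H_\C=U'\bar Q'$ we have $dh=du\,d_rs$, and
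$\|s\mathbf n'\|^{-2}d_rs=d_ls$. This gives
\begin{equation}\label{rho2}
\varrho(\psi)=c\int_{K'_\C\backslash K_\C}\int_{K'}\int_{\bar Q'}
\psi(s\kappa k)\,|\langle\kappa ke,e'\wedge e_\perp\rangle|^2\,d_ls\,d\kappa\,dk.
\end{equation}
Now consider the morphism
\[
\Theta:\big(\bar Q'\times_{\bar Q'\cap K'_\C}K_\C\big)\times(\fu\cap\fp)
\longrightarrow G_\C,\qquad(s,k,\xi)\longmapsto sk\exp\xi.
\]
Its source is smooth and irreducible, of dimension
$\dim\fp'-R(\sigma)+\dim\fk+R(\pi)=\dim\fg$. We parametrize it by $(s,\kappa k,\xi)$, with
$\kappa\in(L'\cap K')\backslash K'$ and $k$ in a local section of $K'_\C\backslash K_\C$.

Translate the differential of $\Theta$ by $s^{-1}$ on the left and by
$(\kappa k\exp\xi)^{-1}$ on the right. The directions $\bar\fq'\cap\fk$, $\kappa$ and $k$
fill up $\fk$, with constant Jacobian. Modulo $\fk$, the remaining directions give
\[
(\bar\fq'\cap\fp')\oplus\Ad(\kappa k)(\fu\cap\fp)\longrightarrow\fp.
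\]
The orthogonal complement of $\bar\fq'\cap\fp'$ in $\fp$ has top exterior power spanned by
$e'\wedge e_\perp$. So the real Jacobian of $\Theta$ is
$c\,|\langle\kappa ke,e'\wedge e_\perp\rangle|^2$. By \eqref{rho2}, the left side of
\eqref{goal} is therefore $c\int\Theta^*(\psi\,dg)=c\deg\Theta\int\psi$. Since
$\beta\neq0$, the Jacobian is not identically zero, and $\deg\Theta>0$.
\end{proof}

\section{Proofs of the main results}

\subsection{Virtual restriction}

For $g\in G(\Q)^+$ let $m_g$ be the $H_0$-invariant probability measure on the compact
orbit $\Gamma\backslash\Gamma gH_0$. We recall the argument of Burger and Sarnak \cite{BS}
in the form that we need.

\begin{lem}\label{equid}
The invariant probability measure on $\Gamma\backslash G_0$ is a weak limit of convex
combinations of the $m_g$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the convex hull of the averaging Hecke operators attached to
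$G(\Q)^+$. It is closed under composition, and its elements preserve integrals and commute
with right translations. So for a real continuous $\psi$, the closure of $\mathcal H\psi$
is compact. Choose $\psi_0$ in it with smallest maximum.

Every average of finitely many Hecke translates of $\psi_0$ has this same maximum. By
compactness there is an $x$ with $\psi_0(gx)=\max\psi_0$ for all $g\in G(\Q)^+$. As
$G(\Q)^+$ is dense in $G_0$, $\psi_0$ is the constant $\int\psi$. By composing operators
we obtain $T_j\in\mathcal H$ with $T_j\psi\to\int\psi$ uniformly, for every $\psi$. The
measures $\psi\mapsto m_1(T_j\psi)$ have the required form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}.1]
If $V(\pi)$ is orthogonal to $V(\sigma)$, the restriction of a harmonic form in $H^\pi$
vanishes on $V(\sigma)$. It is then orthogonal to $H^\sigma$.

Let $\omega\neq0$ be a harmonic form in the sum of the remaining $H^\pi$, and put
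$v=\omega(e')\in C^\infty(\Gamma\backslash G_0)$. Decompose $L^2(\Gamma\backslash G_0)$
into orthogonal irreducible subspaces. Then $f_v$ is a nonempty sum of positive multiples
of functions $f_w$ as in Lemma \ref{degres}. So $f_v|_{H_\C}$ is nonnegative and satisfies
(a) and (b).

Let $v_g$ be the function $h\mapsto v(gh)$, that is, $(j_g^*\omega)(e')$. It is a vector of
$K'$-type $V(\sigma)$ in $L^2(m_g)$. By Lemma \ref{equid}, a sequence of convex
combinations of the $f_{v_g}$ converges to $f_v|_{H_\C}$, pointwise and locally boundedly.
Let $\mu_j$ be the corresponding combinations of the spectral measures $\mu_{v_g}$. By
\eqref{spectral}, Proposition \ref{atom} applies to them.

Hence $\mu_{v_g}(\mathcal N)>0$ for some $g$, where $\mathcal N$ is the neighbourhood given
by Proposition \ref{isol} for $H$ and $\sigma$. By Corollary \ref{detect}, the class of
$j_g^*\omega$ has a nonzero projection to $H^\sigma$.
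\end{proof}

\subsection{The map ``cup product with $[Sh^0H]$''}

\begin{proof}[Proof of Theorem \ref{main}.2]
Write $\Gamma'=H(\Q)\cap K'_f$, with $K'_f$ contained in a small compact open subgroup
$K_f$ of $G(\mathbb A_f)$. Let $(K_f^j)$ be a decreasing sequence of open normal subgroups
of $K_f$ with trivial intersection. Put $\Gamma_j=G(\Q)\cap K'_fK_f^j$. Then
$\bigcap_j\Gamma_j=\Gamma'$, and $\Gamma_j\cap H=\Gamma'$ for large $j$. As
$\Gamma'\backslash X'$ is compact, only finitely many double cosets
$\Gamma'\gamma\Gamma'\subset\Gamma_1$ bring $\gamma X'$ within a given distance of $X'$.
Hence
\begin{equation}\label{far}
\inf_{\gamma\in\Gamma_j\smallsetminus\Gamma'}\operatorname{dist}(X',\gamma X')\longrightarrow\infty.
\end{equation}

Let $\alpha$ be a strongly primitive harmonic form of degree $R(\pi)-d$ on
$\Gamma'\backslash X'$. It is a sum of forms given by nonzero intertwining maps
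$t_a:\sigma_a\to L^2(\Gamma'\backslash H_0)$ with orthogonal images. Put $V=V(\pi)$ and
$b=\sum_at_a\beta_a:V\to C^\infty(\Gamma'\backslash H_0)$, where $\beta_a$ is the map
$\beta$ for $\sigma_a$.

The Gysin class of $\alpha$ on $\Gamma_j\backslash X$ is represented by its direct image, a
closed current. Let $B_j$ be the part of this current carried by $V$. Up to sign, its
scalar product with a form $\eta$ carried by $V$ is
\[
\sum_y\int_{\Gamma'\backslash H_0}\eta(y)\,\overline{b(y)}\,dh,
\]
where $y$ runs through an orthonormal basis of $V$. If all the $\beta_a$ vanish, then
$B_j=0$. This proves the vanishing assertion. Suppose now that $\alpha\neq0$ and that all
the $\beta_a$ are nonzero.

For $P\in\mathcal A$ define a smooth compactly supported $K$-equivariant map
$\Psi:\fp_0\to\mathrm{End}(V)$ by
\[
\Psi(Y)x=\int_{K_\C}P(\exp(Y)k)\,\langle x,ke\rangle\,ke\,dk.
\]
With $\mathsf r$ denoting right translation, define an operator on forms carried by $V$:
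\[
T_P\eta=\dim V\int_{\fp_0}\mathsf r(\exp2Y)\circ\eta\circ\Psi(Y)\,J(Y)\,dY.
\]
On $X$ this is a $G_0$-invariant integral operator. Its kernel is smooth and is supported
within a bounded distance of the diagonal. By \eqref{haar},
$\langle T_P\eta,\eta\rangle=\dim V\int Pf_{\eta(e)}$. So by \eqref{spectral}, $T_P$ acts on
the $\varpi$-isotypic forms by the scalar $\hat P(\chi_\varpi)$.

Now compute $\langle T_PB_j,B_j\rangle$ from the kernel. By \eqref{far}, once $j$ is large
in terms of $P$, no translate of $X'$ other than $X'$ itself contributes. Therefore
\begin{align*}
\sum_\varpi\hat P(\chi_\varpi)\|B_{j,\varpi}\|^2
&=c\int_{\fp'_0}\int_{K_\C}P(\exp(Y)k)\,
\langle\mathsf r(\exp2Y)b(ke),b(ke)\rangle\,dk\,J'(Y)\,dY\\
&=\sum_ac_a\varrho_a(P),
\end{align*}
where $c_a>0$ and $\varrho_a$ is the measure \eqref{rho} for $\sigma_a$. The series converges
absolutely, because $T_P$ is smoothing.

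Fix $P_1=P_0*P_0^\dagger$ with $P_0\in\mathcal A$, and put
\[
\mu_j=\sum_\varpi|\hat P_0(\chi_\varpi)|^2\,\|B_{j,\varpi}\|^2\,\delta_{\chi_\varpi},\qquad
f(g)=\sum_ac_a\varrho_a\big(P_1(\,\cdot\,g^{-1})\big).
\]
The identity above, applied to $P_1$, shows that the $\mu_j$ have bounded mass. Applied to
$P_1*P$, it shows that $\int\hat P\,d\mu_j=\int Pf$ for large $j$. By Lemma \ref{degind} and
Proposition \ref{atom}, $\mu_j(\mathcal N)>0$ for some $j$. By Corollary \ref{detect}, the
Gysin class of $\alpha$ at level $\Gamma_j$ has a nonzero projection to $H^\pi$.

The Gysin map at level $\Gamma_j$ is the one at level $\Gamma_{j+1}$ followed by the
transfer, and the transfer respects Matsushima's decomposition. So the kernels of the
projected maps decrease with $j$. They are finite-dimensional and have zero intersection,
so they are eventually zero.
\end{proof}

\subsection{Orthogonal and unitary groups}

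\begin{proof}[Proof of Theorems \ref{orth} and \ref{unit}]
Parts 1 and 2 of Theorem \ref{orth}, and part 1 of Theorem \ref{unit}, follow from Theorem
\ref{main} and Lemma \ref{Ktypes}.

For cup products, apply Theorem \ref{main}.1 to the diagonal $G\subset G\times G$ and the
class $\alpha\otimes\beta$. The criterion is that $V(\pi_1)\wedge V(\pi_2)$ be not orthogonal
to $V(\sigma)$. The group $GL(E)$ acts on this product by $\det^{k+l}$. So $\sigma$ must have
partition $((k+l)^p)$, which is orthogonal only if $k+l\leq q/2$. Conversely, for the
partition $(k^p)$ we have $\fu\cap\fp=E\otimes W$, with $W$ isotropic of dimension $k$. If
$k+l\leq q/2$, we can move the two isotropic spaces by $SO(q)$ so that their sum is direct
and isotropic. The product of the two vectors $e(\fq)$ is then a nonzero multiple of a third.

Let $O(p,q)\subset U(p,q)$. The orthogonal projection identifies $\fp^+$ with
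$\fp'=E\otimes F$. It takes the $K$-type of $(\lambda,p\times q)$ onto the whole summand
$E^\lambda\otimes F^{\lambda^*}$ of \eqref{cauchy}. This summand contains a $V(\sigma)$ if
$\lambda$ is orthogonal, and is orthogonal to all of them otherwise. Finally
$\fp^+\cap\fp'=0$, so $\Lambda^{pq}\fp^+$ is not orthogonal to $e_\perp$. Theorem
\ref{main}.2, with $\sigma$ trivial, shows that the class of $Sh^0H$ is nonzero.
\end{proof}

\subsection{The whole cohomology in small degree}

We prove Theorem \ref{degrees}.

\paragraph{Small partitions.}
Let $E_z$ and $F_z$ be the eigenspaces of $Z$, with $\dim E_0=p-2a$ and $\dim F_0=q-2b$. The
space $\fl\cap\fp=\bigoplus_zE_z\otimes F_{-z}$ has dimension $pq-2|\lambda|$, and this is at
most $(p-2a)(q-2b)+2ab$. Hence $|\lambda|\geq aq+bp-3ab$. We obtain three facts.
\begin{itemize}
\item[(i)] If $a=0$, then $\lambda=(b^p)$. If $a\geq1$, then $|\lambda|\geq q$. This needs only
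$p\geq3$.
\item[(ii)] If $a,b\geq1$, then in degree $\leq p+q-3$ the representation has only strongly
primitive cohomology.
\item[(iii)] If $\hat\lambda/\lambda$ has an empty row and an empty column, then
$|\lambda|\geq p+q-2$.
\end{itemize}
For (i) and (ii), evaluate the bound at the corners of the range of $(a,b)$, noting that $a=1$
if $p=3$ and, in (ii), that $b=1$ if $q=3$. In (ii) this gives $|\lambda|\geq p+q-4$. Moreover
$H^1(\hat X_L)\neq0$ only if $\dim E_0=\dim F_0=1$, and then the bound is
$p+q-3+(p-3)(q-3)/4$. So (ii) follows from \eqref{isotypic}.

In (iii) there are eigenvalues $z$ on $E$ and $y$ on $F$ with $F_{-z}=0$ and $E_{-y}=0$. They
cannot both be zero. If neither is, then $\dim\fl\cap\fp\leq(p-2)(q-2)$. If, say, $z=0$, then
$\dim\fl\cap\fp\leq(p-1)(q-2)/2\leq(p-2)(q-2)$. This proves (iii).

Let $\Gr_m$ be the Grassmannian of oriented $p$-planes in $\R^{p+m}$, taken to be a point if
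$m=0$. For $\lambda=(i^p)$ we have $\hat X_L=\Gr_{q-2i}$. The Schubert cells of $\Gr_m$ outside
$\Gr_{m-1}$ have dimension at least $m$. So for $j<m\leq q$,
\begin{equation}\label{grass}
H^j(\Gr_q)\xrightarrow{\ \sim\ }H^j(\Gr_m)\hookrightarrow H^j(\Gr_{m-1}).
\end{equation}

\paragraph{Restriction.}
Let $\omega\neq0$ have degree $k\leq p+q-3$. For a component of type $(i^p)$, $i\geq1$, we have
$k-pi<q-2i$, so \eqref{grass} applies. The same holds for the transposed partitions. Together
with (ii), this shows that $\omega$ is a sum of products of strongly primitive classes by
invariant forms.

Choose $\lambda$ of largest size among the components of $\omega$. Multiplication by an
invariant form preserves isotypic components. The restriction of a class in $H^{\lambda_1}$
involves only $\lambda_1$ and partitions of smaller size. So the $\lambda$-component of the
restriction of $\omega$ comes only from the $\lambda$-component of $\omega$.

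If $\lambda=(i^p)$ with $i\geq1$, this component is nonzero for $H_1$, by Theorem \ref{orth}.1,
\eqref{isotypic} and \eqref{grass}. For the transposed partitions use $H_2$. For any other
nonempty $\lambda$, use (ii), (iii) and Theorem \ref{orth}.1, for $H_1$ or for $H_2$.

It remains to treat an invariant form $\omega$ whose two restrictions vanish. They are
invariant, hence harmonic, so they vanish as forms. The same is then true of each component
$\omega_\tau\in E^\tau\otimes F^{\tau^*}$. By invariance and density, $\omega_\tau$ vanishes on
$E\otimes F'$ for every hyperplane $F'\subset F$. The forms with this property make up a
$GL(E)\times GL(F)$-submodule of $E^\tau\otimes F^{\tau^*}$, which is proper, hence zero, if
$\tau_1<q$. So $\omega_\tau\neq0$ forces $\tau_1=q$, and likewise $\tau^*_1=p$. Then
$k\geq p+q-1$, a contradiction.

\paragraph{The Gysin map.}
Let $\alpha\neq0$ be a class of degree $k\leq q-2$ for $H_1$. By (i) for $O(p,q-1)$, its
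components have types $(i^p)$. With $m=q-1-2i$ we have $k-pi<m$. By \eqref{grass}, each
component is a sum $\sum\alpha_a\wedge c_a$, where $\alpha_a\in H^{(i^p)}$ and the $c_a$ are
invariant forms on $X$ whose restrictions to $\Gr_{m-1}$ are linearly independent.

Take $i$ maximal. By the projection formula, the component of type $((i+1)^p)$ of the Gysin
class of $\alpha$ is $\sum\tilde\alpha_a\otimes c_a|_{\Gr_{m-1}}$, where $\tilde\alpha_a$ is the
strongly primitive projection of the Gysin class of $\alpha_a$. By Theorem \ref{orth}.2 this is
nonzero at all deep enough levels.

\paragraph{Optimality.}
Let $p$ be even and $\dim F=n\geq3$. We claim that a closed current carried by the
$SO(p)$-invariant part of the summand of \eqref{cauchy} indexed by the hook $(n,1^{p-1})$ is
exact. Indeed, that summand is $S^{n-1}E\otimes S^{p-1}F$ as a module over $SO(p)\times SO(n)$.
Its $SO(n)$-types have highest weights $(j,0,\dots,0)$ with $j$ odd. On the other hand, $SO(p)$
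acts trivially on a cohomological $K$-type only if its partition is some $(i^p)$, and then the
coordinates of its highest weight are $0$ or $\pm p$. By (V3), the current is orthogonal to all
harmonic forms.

If $q$ is odd, let $\alpha$ be the Euler form of $F'$ for $H_1$. It is a nonzero invariant
element of $S^{q-1}E\otimes\Lambda^{q-1}F'$. Its direct image is carried by the $K$-span of
$\alpha\wedge e_\perp$. By the claim with $n=q$, it is exact at every level.

If $q$ is even, let $\pi$ have partition $(1^p)$. We have $H^\pi(Sh^0G)\neq0$ by Theorem
\ref{orth}.2. Let $c_0\in S^{q-2}E\otimes\Lambda^{q-2}F_0$ be the Euler form of $\hat X_L$. By
(V3) there is a nonzero harmonic form of degree $p+q-2$ carried by the $K$-span of $e\wedge c_0$.
This span is $SO(p)$-invariant and has type $(q-1,1^{p-1})$. That partition has $p$ rows, so the
restrictions to $H_2$ vanish. The restrictions to $H_1$ are exact, by the claim with $n=q-1$.
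This completes the proof of Theorem \ref{degrees}.\qed

\section{Generalizations and perspectives}

\paragraph{Other groups.}
The hypothesis that a group is classical enters only through Proposition \ref{isol}. That
proposition holds for any group if $\pi$ is isolated in the unitary dual, a condition made
explicit by Vogan \cite{V2}. Indeed, suppose that representations $\varpi_j$ contain $V(\pi)$ and
that their infinitesimal characters tend to $\chi_0$. Their normalized coefficients of type
$V(\pi)$ are equicontinuous, and by (V2) every limit is a coefficient of $\pi$. So Theorem
\ref{main} holds for arbitrary $H\subset G$, without any use of the trace formula, whenever the
target representation is isolated.

\paragraph{Non-holomorphic classes.}
The first assertion of \cite[Conj.~8.6]{B} predicts that the strongly primitive restriction from
$U(p,q)$ to $O(p,q)$ vanishes on $H^{\lambda,\mu}$ when $\lambda$ and $\hat\mu$ are both
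nonempty. This is not correct, nor is \cite[Lemme 2.5]{B}, which suggests it. Take
$\lambda=(i^p)$ and $\hat\mu=(j^p)$ with $i+j\leq q/2$, and identify $E$ and $F$ with their duals.
We may choose $\fu\cap\fp=(E\otimes W_1)\oplus(E\otimes W_2)$ with $W_1\oplus W_2$ isotropic. This
space projects isomorphically onto $E\otimes(W_1\oplus W_2)\subset\fp'$. By Theorem \ref{main},
the restriction of $H^{\lambda,\mu}(Sh^0G)$ to $\prod_gH^{((i+j)^p)}(Sh^0H)$ is injective. For
$i=j=1$ its source is nonzero as soon as $G$ contains a subgroup of type $U(p,q-1)$, by Theorem
\ref{unit}.1.

\paragraph{What remains.}
We have not proved Proposition \ref{isol} for exceptional groups or for triality forms, and we
have not treated noncompact quotients. We expect the bounds of Theorem \ref{degrees} to be optimal
for all parities of $p$ and $q$, but we have proved this only in the cases stated.

\end{document}
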